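# Planar fronts beyond the sideband instability: the Kuramoto–Sivashinsky equation for reaction-diffusion systems and Arrhenius flames

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar fronts of two-dimensional reaction-diffusion systems with unequal diffusion coefficients, just after they have lost stability to transverse waves with wave numbers $|k|\lesssim\varepsilon$. The essential spectrum may touch the imaginary axis. We prove that the position of the perturbed front solves the Kuramoto–Sivashinsky equation up to a small residual, and that its slope remains $O(\varepsilon^3)$ up to a logarithm. This holds for all time in channels of up to exponentially large width, and for exponentially long times in the whole plane. In such channels the mean speed changes by $O(\varepsilon^6)$, uniformly in the width, and this order is attained. All hypotheses are verified for the thermo-diffusive combustion model with Arrhenius kinetics and large finite activation energy.

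## 1. Introduction

A planar front of the reaction-diffusion system
$$u_t=D\Delta u+f(u),\qquad u\in\mathbb R^n,\quad (x_1,y)\in\mathbb R^2,\tag{1.1}$$
is a solution $\phi(x_1-ct)$ that connects two rest states. When $D=I$, the transverse variable only moves the spectrum of the front to the left. Kapitula [K] used this to deduce multidimensional stability from one-dimensional stability. Ghazaryan, Latushkin and Yang [GLY] extended his theorem to fronts of combustion type, whose essential spectrum reaches the imaginary axis, by combining a weighted and an unweighted norm. They name a general matrix $D$ as the goal of the theory, and the sideband instability as one of the obstacles. De Rijk and van Winden [RW] have since treated bistable fronts with general $D$, assuming that this instability is absent. This paper describes what happens when it is present.

The main example is the thermo-diffusive model for temperature $T$ and fuel $Y$,
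$$T_t=\Delta T+w,\qquad Y_t=d\,\Delta Y-w,\qquad w=\tfrac12\beta^2Ye^{\beta(1-1/T)},\tag{1.2}$$
with $w=0$ for $T\le0$. Up to scaling, this is the system that motivates [GLY]. There $d<1$, while here $d$ is slightly larger than $1$. In 1977 Sivashinsky [Si] found by formal asymptotics that, for large $\beta$, the flat flame becomes unstable at $d\approx1+2/\beta$, and that its rescaled position then obeys
$$h_\tau+\tfrac12h_\xi^2+h_{\xi\xi}+h_{\xi\xi\xi\xi}=0.\tag{1.3}$$
Kuramoto [Ku] obtained the same equation for general reaction-diffusion fronts.

Parts of this picture have been proved. Terman [Te] and Glangetas and Roquejoffre [GR] studied the dispersion relation and steady bifurcations of flames at large activation energy. Haragus and Scheel [HS] constructed almost planar traveling interfaces. Equation (1.3) has been derived on bounded intervals of $\tau$ from a Stefan problem [BHL] and from a geometric law of motion [AHW], and van Baalen [vB] obtained it as a phase equation for the complex Ginzburg–Landau equation. We know of no earlier rigorous derivation of the time-dependent equation for fronts of (1.1) or (1.2).

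We prove two results. Theorem 8.2 concerns any front with the product structure of Hypothesis 3.2, near a nondegenerate sideband threshold.

* Equation (1.3) governs the front on every time window of bounded length in $\tau$. The perturbation need not be localized, and the displacement need not be bounded.
* In the plane, the slope is $O(\varepsilon^3\log(2+\tau))$ up to time $\exp(\varepsilon^{-1/3})$.
* In a periodic channel of width $L/\varepsilon$, where $L\le\exp(\varepsilon^{-1/3})$, the solution is global and has slope $O(\varepsilon^3\log(2+L))$. Its mean speed is $c+O(\varepsilon^6)$ uniformly in $L$. For fixed $L$ and small $\varepsilon$, it eventually stays near the attractor of (1.3).

Theorem 9.3 shows that (1.2) satisfies all the hypotheses for every sufficiently large $\beta$. For Arrhenius flames the conclusions are therefore unconditional.

Several ingredients come from earlier work. The two norms and the product structure are from [GLY]. Coordinates attached to the interface, with a forced equation for its position, are used in [RW]. Mode filters are due to Schneider [Sc], and the comparison of attractors follows the idea of [MS].

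We also need a bound for (1.3) with a bounded force. Published absorbing-ball estimates grow like a power of $L$ [CEES, GO, IKX], and the logarithmic estimates of [O, GJO] concern time averages of derivatives. Neither suffices in very wide channels, so the required bound is proved in the Appendix as an auxiliary result. Its proof draws on the comparison with the inviscid equation in [GO], the logarithmic velocity bound for bounded potentials in [KKS], and iteration over scales as in [AL].

The exponent $1/3$ is not claimed to be optimal. The chaotic solutions of (1.3) found in [WZ] are followed by flames on arbitrarily long intervals of $\tau$, but we do not prove that chaos persists for infinite time.

## 2. Outline and notation

Section 3 lists the assumptions. Sections 4 and 5 contain the linear theory. In Section 6 we derive the evolution equations, and in Section 7 we estimate their nonlinear terms. The main theorem is proved in Section 8 and applied to (1.2) in Section 9.

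We write $\|\cdot\|$ for the supremum norm in space. For a weight $\gamma(z)$ we put
$$\|V\|_\gamma=\|\gamma V\|,\qquad \|V\|_{\mathcal H}=\|V\|_{C^2}+\|\gamma V\|_{C^2}.$$
Constants $C$ do not depend on $\varepsilon$, the data, the time or the period. The relation $a\asymp b$ means $a/C\le b\le Ca$. Section 9 and the Appendix use their own auxiliary notation.

## 3. Assumptions

The system depends on a parameter $\ell\in[\ell_*,\ell^*]$, and we decrease $\ell^*$ when necessary.

**Hypothesis 3.1.** The matrix $D$ is diagonal and positive, $f$ is smooth, and there is a front $\phi$ with speed $c>0$ and $\phi(-\infty)=0$. The quantities $D$, $c$, $f\in C^\infty_{\rm loc}$ and $\phi\in L^\infty$ are continuous in $\ell$. There are $\omega_\pm>0$ such that $|\phi'(z)|\le Ce^{-\omega_\pm|z|}$ for $\pm z\ge0$.

By the profile equation, the higher derivatives of $\phi$ obey the same bound.

**Hypothesis 3.2.** There is a splitting $u=(u_1,u_2)\in\mathbb R^{n_1}\times\mathbb R^{n_2}$ with $f(u_1,0)=0$. For every real $p$, the eigenvalues of $\partial_{u_2}f_2(0)-p^2D_2$ have negative real parts.

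This is the structure of [GLY] with $A_1=0$. The case $n_1=0$ covers bistable fronts and pulses.

Fix a smooth positive weight $\gamma$, equal to $e^{\alpha_\pm z}$ for large $\pm z$, where $0\le\alpha_\pm<\omega_\pm$. On the functions $v(z)$ for which $\gamma v$ is bounded and uniformly continuous, consider
$$\mathcal L_k=D(\partial_z^2-k^2)+c\partial_z+f'(\phi),\qquad k\in\mathbb R .$$

**Hypothesis 3.3.** At $\ell=\ell_*$, zero is an isolated, algebraically simple eigenvalue of $\mathcal L_0$, and the operators $\mathcal L_k$ have no other spectrum in $\operatorname{Re}\lambda\ge0$. The continuation of this eigenvalue,
$$\lambda(k)=\mu k^2-\kappa k^4+O(k^6),$$
satisfies $\mu=0$ and $\kappa>0$ at $\ell_*$, and $\mu>0$ for $\ell>\ell_*$.

We put $\varepsilon=(\mu/\kappa)^{1/2}$. Thus $\varepsilon\to0$ exactly when $\ell\to\ell_*$.

## 4. The critical eigenvalue and mode filters

Fix $k_0>0$ so small that, for $|k|\le4k_0$, the eigenvalue $\lambda(k)$ is real, simple and isolated, and
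$$\lambda(k)\le\kappa(\varepsilon^2k^2-k^4/2).\tag{4.1}$$
Write its Riesz projection as $P_k=\Phi(k)\langle e_k,\cdot\rangle$ with $\Phi(k)=P_k\phi'\neq0$. Then $\lambda$, $\Phi$ and $e_k$ are analytic in $k^2$, and
$$\Phi(0)=\phi',\qquad\langle e_k,\Phi(k)\rangle=\langle e_k,\phi'\rangle=1,\qquad\langle e_0,D\phi''\rangle=-c/2.\tag{4.2}$$
The last identity follows by applying $e_0$ to $\mathcal L_0(z\phi')=2D\phi''+c\phi'$.

Let $0\le\chi\le1$ be smooth and even, equal to $1$ on $[-k_0,k_0]$ and supported in $[-2k_0,2k_0]$. A function of $y$ is *band-limited* if its Fourier transform is supported in $[-2k_0,2k_0]$. With $\mathsf k=-i\partial_y$, define
$$\Pi=\chi(\mathsf k)\langle e_{\mathsf k},\cdot\rangle,\qquad\mathcal P=\Phi(\mathsf k)\Pi .$$
On band-limited functions, a symbol may be cut off smoothly outside $[-3k_0,3k_0]$. The multiplier is then a convolution with a Schwartz kernel, so it acts on functions of linear growth. If such a symbol $g$ vanishes to order $j$ at zero, then
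$$\|g(\mathsf k)q\|\le C\|\partial_y^jq\|.\tag{4.3}$$
This also holds for $g=1-\chi$ and every $j$.

## 5. Semigroup estimates

Let $\mathcal L=D\Delta+c\partial_z+f'(\phi)$.

**Lemma 5.1.** *There is $\nu>0$ such that, for bounded band-limited $g$,*

(a) $\|e^{t(\mathcal L-\mathcal P)}V\|_\gamma\le Ce^{-\nu t}\|V\|_\gamma$ *for $t\ge0$;*

(b) $\|e^{t(\lambda-\chi)(\mathsf k)}g\|\le Ce^{-\nu t}\|g\|$ *for $t\ge0$;*

(c) $\|\partial_y^je^{t\lambda(\mathsf k)}g\|\le C_j(1+t)^{-j/4}\|g\|$ *for $0\le t\le\varepsilon^{-4}$.*

*Proof.* All three bounds are standard for $t\le1$, so let $t\ge1$.

Put $\mathcal M_k=\mathcal L_k-\chi(k)P_k$. At $\ell_*$ its spectrum lies in the open left half-plane for every $k$, because the critical eigenvalue becomes $\lambda(k)-\chi(k)<0$. These operators are sectorial, have a common domain, and are continuous in $(k,\ell)$. Hence
$$\|e^{t\mathcal M_k}\|\le Ce^{-2\nu(1+k^2)t}$$
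for bounded $k$ and $\ell$ near $\ell_*$. For large $k$ the same estimate follows from $\|e^{t\mathcal L_k}\|\le e^{(C-k^2\min D_{jj})t}$, which holds because $D$ is diagonal.

The first two $k$-derivatives of $\mathcal M_k$ are bounded operators of norm at most $C(1+|k|)$. By Duhamel's formula, those of $e^{t\mathcal M_k}$ have norm at most $Ce^{-\nu(1+k^2)t}$. The inverse Fourier transform is therefore an operator-valued kernel of norm at most $Ce^{-\nu t}(1+y^2)^{-1}$. This proves (a), and the same argument proves (b).

For (c), substitute $k=t^{-1/4}k'$. By (4.1) and $\varepsilon^2t^{1/2}\le1$, the resulting cut-off symbols form a bounded set of Schwartz functions. ∎

## 6. The evolution equations

We take initial data
$$u(0,x_1,y)=(\phi+v^0)(x_1-q^0(y),y),\tag{6.1}$$
with $\|v^0\|_{\mathcal H}$ and $\|q^0_y\|_{C^5}$ finite. We write the solution as
$$u(t,x_1,y)=\phi(z)+V(t,z,y),\qquad z=x_1-ct-q(t,y).\tag{6.2}$$
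Every choice of $q$ determines $V$. We choose $q$ by
$$q_t=\lambda(\mathsf k)q+\tfrac c2\chi(\mathsf k)(q_y^2)-b,\qquad b=\Pi V,\qquad q(0)=\chi(\mathsf k)q^0.\tag{6.3}$$

This is locally well posed. The semilinear system (1.1) has a unique solution as long as it stays bounded. Put $z_0=x_1-ct-q(0,y)$. The weight $\gamma(z_0)$ has bounded logarithmic derivatives, so $\gamma(z_0)(u-\phi(z_0))$ stays bounded in $C^2$ on compact subintervals of the existence interval. With $u$ given, (6.3) is thus a locally Lipschitz differential equation for $q-q(0)$ in the Banach space of bounded band-limited functions. The pair $(q,V)$ continues as long as $\|V\|$ and $\|q_t\|$ stay bounded. If $q^0$ and $v^0$ are periodic in $y$, so are $q$ and $V$.

Substitution of (6.2) into (1.1) gives
$$V_t=\mathcal LV+(q_t-q_{yy}D)\phi'+q_y^2D\phi''+\mathcal R,$$
where
$$\mathcal R=f(\phi+V)-f(\phi)-f'(\phi)V+q_tV_z+D\big(q_y^2V_{zz}-2q_yV_{zy}-q_{yy}V_z\big).$$
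Set $Z=V+(\Phi(\mathsf k)-\phi')q$. By (4.2) and (4.3),
$$\Pi Z=b,\qquad\|Z-V\|_\gamma\le C\|q_{yy}\|.\tag{6.4}$$
Since $\mathcal L(q\phi')=q_{yy}D\phi'$ and $\mathcal L\Phi(\mathsf k)q=\Phi(\mathsf k)\lambda(\mathsf k)q$, we obtain
$$Z_t=(\mathcal L-\mathcal P)Z+q_y^2D\phi''+\tfrac c2(\Phi\chi)(\mathsf k)(q_y^2)+\mathcal R.\tag{6.5}$$
Applying $\Pi$ gives
$$b_t=(\lambda-\chi)(\mathsf k)b+g_0(\mathsf k)(q_y^2)+\Pi\mathcal R,\qquad g_0=\chi\langle e_k,D\phi''\rangle+\tfrac c2\chi^2 .\tag{6.6}$$
By (4.2), $g_0(0)=0$. This cancellation makes $b$ smaller than $q_y^2$.

## 7. Nonlinear estimates

For $t_*$ in the interval of existence, put
$$A=\|V(0)\|_{\mathcal H}+\sup_{[0,t_*]}\big(\|V\|_\gamma+\|q_t\|+\|q_{yy}\|+\|q_y\|^2\big).$$
The perturbation does not decay in time, so it keeps feeding the undamped component $V_1$ behind the front. The next lemma shows that transport prevents this input from accumulating.

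**Lemma 7.1.** *If $A$ is sufficiently small, then $\|V\|+\|\gamma V\|_{C^2}\le CA$ on $[0,t_*]$.*

*Proof.* By continuity we may assume that $\|V\|$ is below a small fixed constant. Regard $V$ as a function of $(t,x,y)$, where $x=z+q$. Then
$$V_t=D\Delta V+cV_x+f(\phi+V)-f(\phi)+(q_t-q_{yy}D)\phi'+q_y^2D\phi'',\tag{7.1}$$
with $\phi$ evaluated at $z$. By Hypothesis 3.2, $f(u)=B(u)u_2$ with $B$ smooth, and
$$f(\phi+V)-f(\phi)-f(V)=O(|\phi||V|).$$
Let $\varpi=\min(1,e^{\theta z})$ with $0<\theta\le\omega_--\alpha_-$. Since $|\phi|\le C\gamma\varpi$,
$$V_t=D\Delta V+cV_x+B(V)V_2+O(A\varpi).$$

Let $\mathcal G$ be the fundamental solution of $\partial_t-D_2\Delta-c\partial_x-B_2(0)$. The spectral condition in Hypothesis 3.2 persists under small imaginary shifts of the frequency. Hence, for some $\rho>0$ and all small $\theta\le\rho/2$,
$$\iint|\mathcal G(t,x,y)|\,e^{\theta(|x|+|y|)}\,dx\,dy\le Ce^{-\rho t}.$$
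The function $\log\varpi$ is $\theta$-Lipschitz in each of $t,x,y$. The Duhamel operator of $\mathcal G$ is therefore bounded on functions dominated by $e^{-\rho t/2}+\varpi$. A Neumann series in the small coefficient $B_2(V)-B_2(0)$ gives
$$|V_2|\le CA(e^{-\rho t/2}+\varpi).$$

For $z\ge0$ we have $|V|\le C\|V\|_\gamma\le CA$. For $z<0$, each component of $V_1$ solves a scalar equation with source bounded by $CA(e^{-\rho t/2}+e^{\theta z})$. Moreover,
$$(\partial_t-D_{jj}\Delta-c\partial_x)(-e^{\theta z})=\theta\big(c+q_t+D_{jj}\theta(1+q_y^2)-D_{jj}q_{yy}\big)e^{\theta z}\ge\tfrac12c\theta e^{\theta z}.$$
The maximum principle with barriers $\pm CA(3-e^{-\rho t/2}-e^{\theta z})$ yields $|V_1|\le CA$.

Finally, all $y$-derivatives of $q_t$, $q_{yy}$ and $q_y^2$ are $O(A)$, because $q$ is band-limited. Apply the gradient estimate for the heat equation, with weight $\gamma(x-q)$, to (7.1) and then to its spatial derivative, on time intervals of length at most one. This gives $\|\gamma V\|_{C^2}\le CA$. ∎

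The next statement shows that the slope controls everything else, on time intervals of any length.

**Proposition 7.2.** *There is $m_0>0$ with the following property. Suppose that $\varepsilon\le m\le m_0$,*
$$\|\partial_y^jq^0\|\le m^{2+j}\quad(1\le j\le6),\qquad\|v^0\|_{\mathcal H}\le m^4,$$
*and $\|q_y\|\le m^3$ on $[0,t_*]$. Then $A\le Cm^4$, and on $[0,t_*]$*
$$\big\|q_t+\mu q_{yy}+\kappa q_{yyyy}-\tfrac c2q_y^2\big\|\le C\big(m^7+m^4(1+t)^{-3/2}\big).\tag{7.2}$$

*Proof.* By (4.3), $\|q(0)-q^0\|_{C^2}\le Cm^4$. Thus $A\le Cm^4$ when $t_*=0$. By continuity it suffices to prove the assertion under the extra assumption $A\le m^3$.

Lemma 7.1 gives $\|\mathcal R\|_\gamma\le Cm^3A$, and clearly $\|\partial_y(q_y^2)\|\le2m^3A$. Lemma 5.1(a),(b), applied to (6.5) and (6.6), now yields
$$\|Z\|_\gamma\le Cm^4,\qquad\|b(t)\|\le C(m^4e^{-\nu t}+m^3A).\tag{7.3}$$

Use Duhamel's formula for (6.3), starting from $t_0=\max(0,t-m^{-4})$. For $1\le j\le6$, the $j$-th derivative of the free term is $O(m^{2+j})$. If $t_0=0$, this follows from the assumption on the data. If $t_0>0$, it follows from Lemma 5.1(c) and $\|q_y(t_0)\|\le m^3$. Therefore
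$$\|q_{yy}(t)\|\le Cm^4+C\int_{t_0}^t(1+t-t')^{-1/2}\big(m^6+\|b(t')\|\big)dt'\le C(m^4+mA)\le Cm^4 .$$
By (6.3), (6.4) and (7.3), the same bound holds for $\|q_t\|$ and $\|V\|_\gamma$. Hence $A\le Cm^4$.

For $j=6$, we put one derivative on $q_y^2$ and find
$$\|\partial_y^6q(t)\|\le Cm^8+C\int_{t_0}^t\Big(\frac{m^7}{(1+t-t')^{5/4}}+\frac{\|b(t')\|}{(1+t-t')^{3/2}}\Big)dt'\le C\big(m^7+m^4(1+t)^{-3/2}\big).$$
By (6.3) and (4.3), the left side of (7.2) is at most $C(\|\partial_y^6q\|+\|\partial_y(q_y^2)\|+\|b\|)$. ∎

## 8. Saturation and the Kuramoto–Sivashinsky limit

### 8.1. The rescaled equation

Put
$$\tau=\kappa\varepsilon^4t,\qquad\xi=\varepsilon y,\qquad q(t,y)=-\kappa c^{-1}\varepsilon^2h(\tau,\xi).$$
Define $F$ by
$$h_\tau+\tfrac12h_\xi^2+h_{\xi\xi}+h_{\xi\xi\xi\xi}=F.\tag{8.1}$$
Then (7.2) becomes
$$\|F\|\le C\varepsilon^{-6}\big(m^7+m^4(1+t)^{-3/2}\big).\tag{8.2}$$
The following estimate is proved in the Appendix.

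**Proposition 8.1.** *Let $h$ solve (8.1) on $[0,\Theta]\times\mathbb R$ with $|F|\le1$. Assume that $h_\tau$, $h_\xi$ and all their $\xi$-derivatives are bounded and continuous. Let $M_0=\|h_\xi(0)\|$. Then*
$$\|h_\xi\|\le C\big(M_0+\log(2+\Theta)\big).$$
*If $h$ is $L$-periodic, then also*
$$\|h_\xi\|\le C\big(M_0+\log(2+L)\big),\qquad\|h(\Theta)\|\le\|h(0)\|+C(1+\Theta+M_0^2).$$

### 8.2. Global existence and validity

**Theorem 8.2.** *Assume Hypotheses 3.1–3.3. There are $\varepsilon_0,C>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$ and $1\le K\le\varepsilon^{-1/3}$. Let the data (6.1) satisfy*
$$\|\partial_y^jq^0\|\le K\varepsilon^{2+j}\quad(1\le j\le6),\qquad\|v^0\|_{\mathcal H}\le K\varepsilon^4 .$$
*Consider either of two cases.*

* *The plane: $0\le t\le\exp(\varepsilon^{-1/3})$ and $M=K+\log(2+\tau)$.*
* *A channel: $q^0,v^0$ have period $L/\varepsilon$ in $y$ with $L\le\exp(\varepsilon^{-1/3})$, $0\le t<\infty$, and $M=K+\log(2+L)$.*

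*Then, in the stated range of times:*

1. *The solution exists, has the form (6.2), and satisfies*
$$\|q_y\|\le C\varepsilon^3M,\qquad\|q_{yy}\|+\|V\|+\|V\|_\gamma\le C\varepsilon^4M^{4/3}.$$
2. *The rescaled position solves (8.1) with*
$$\|F\|\le C\varepsilon M^{7/3}+C\varepsilon^{-2}M^{4/3}(1+t)^{-3/2}.$$
*In particular, $\|F\|\le C\varepsilon M^{7/3}$ for $\tau\ge\varepsilon^2$.*
3. *If $\bar h$ solves (1.3) with $\bar h(\tau_0)=h(\tau_0)$, then $\|h-\bar h\|_{C^1}\le C_1\varepsilon$ on $[\tau_0,\tau_0+\Theta]$. Here $\tau_0\ge0$ is arbitrary, and $C_1$ depends only on $\Theta$ and on an upper bound for $M$ on this interval.*

*In a channel, moreover:*

4. $\limsup_{t\to\infty}\|q(t)\|/t\le C\varepsilon^6$.
5. *Let $\mathcal A_L$ be the global attractor for the slopes of $L$-periodic solutions of (1.3). Given $K$, $L$ and $\eta>0$, there are $\Theta$ and $\varepsilon_1>0$ such that $\operatorname{dist}_{L^\infty}(h_\xi(\tau),\mathcal A_L)\le\eta$ for all $\tau\ge\Theta$ and $\varepsilon<\varepsilon_1$.*

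*Proof.* First take $m=\varepsilon^{7/8}$. The data satisfy the assumptions of Proposition 7.2, and $\|q_y(0)\|\le m^3/2$. Consider any interval $[0,t_*]$ in the stated range on which the solution exists and $\|q_y\|\le m^3$. For $\tau\le1$, Duhamel's formula for (8.1) gives
$$\|h_\xi(\tau)\|\le CK+C\int_0^\tau(\tau-\tau')^{-1/4}\big(\|h_\xi\|^2+\|F\|\big)d\tau'.$$
By (8.2), the contribution of $F$ is at most
$$C(m^7\varepsilon^{-6}+m^4\varepsilon^{-3}),\tag{8.3}$$
which is less than one. Hence $\|h_\xi\|\le CK$ up to a time $\tau_1=K^{-4/3}/C$.

For $\tau\ge\tau_1$ we have $t\ge\varepsilon^{-3}$, so $\|F\|\le C\varepsilon^{1/8}\le1$. Proposition 8.1 applies from time $\tau_1$; its regularity assumption holds because $q$ is band-limited. It gives $\|h_\xi\|\le CM$. Since $M\le C\varepsilon^{-1/3}$,
$$\|q_y\|\le C\varepsilon^3M\le C\varepsilon^{8/3}\le m^3/2.$$
Thus the slope never reaches $m^3$. By Proposition 7.2 and Lemma 7.1, $V$ and $q_t$ stay bounded, so the solution continues through the whole range. Applying these two results again, now with $m^3=C\varepsilon^3M$, proves (1) and (2).

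By Proposition 8.1 with $F=0$, the solution $\bar h$ exists and has slope at most $C(M+\log(2+\Theta))$. Subtracting the equations gives
$$\|(h-\bar h)(\tau)\|_{C^1}\le C(M,\Theta)\int_{\tau_0}^\tau(\tau-\tau')^{-1/4}\big(\|h-\bar h\|_{C^1}+\|F\|\big)d\tau'.$$
With the new value of $m$, the quantity (8.3) is $O(\varepsilon M^{7/3})$. The singular Gronwall inequality proves (3).

Assertion (4) is the last estimate of Proposition 8.1, written in the original variables.

For (5), recall that $\mathcal A_L$ exists and attracts bounded sets of mean-zero periodic functions in $L^2$ [CEES, Tm]. By parabolic smoothing it also attracts them in $L^\infty$. Choose $\Theta$ so that all slopes of size at most $CM$ are within $\eta/2$ of $\mathcal A_L$ after time $\Theta$. Then apply (3) with $\tau_0=\tau-\Theta$. ∎

**Corollary 8.3.** *For all small $\varepsilon$ and all sufficiently large $L\le\exp(\varepsilon^{-1/3})$, the channel contains a solution whose mean speed is at least $c+\varepsilon^6/C$.*

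*Proof.* At period $2\pi$, the equation for $h_\xi$ has a supercritical bifurcation. Indeed, on the center manifold the first Fourier coefficient satisfies $\dot a=(k^2-k^4)a-\frac1{12}|a|^2a+\cdots$. So there is a compact interval $[L_1,L_2]$ of periods, with $2\pi<L_1<L_2$, for which a circle of nonzero equilibria is uniformly exponentially attracting.

Choose $\eta$ and $\Theta$ so that the time-$\Theta$ map sends the $\eta$-neighborhood of the circle into its $\eta/2$-neighborhood, while the mean of $h_\xi^2$ stays bounded below along the way. Take $v^0=0$, and take $q^0$ with rescaled slope on the circle. By (4.3) and repeated use of (3), the front returns to this neighborhood at every multiple of $\Theta$. Averaging (8.1) and using (2) gives the lower bound on the speed. Finally, every large $L$ is an integer multiple of a number in $[L_1,L_2]$. ∎

## 9. The combustion model

Let $d=1+\ell/\beta$ with $0\le\ell\le3$. In this section constants are independent of $\ell$ and of large $\beta$, and $o(1)$ refers to $\beta\to\infty$.

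A *flame* is a solution of
$$T''+cT'+w=0,\qquad dY''+cY'=w,$$
with $c>0$ and $Y>0$, that converges exponentially to $(1,0)$ at $-\infty$ and to $(0,1)$ at $+\infty$. We put
$$s=1-T,\qquad\omega=c/d,\qquad a=e^{\omega z}Y',\qquad G=\beta(T+dY-1),$$
and translate so that $s(0)=1/\beta$.

**Lemma 9.1.** *Every flame satisfies $c=1+o(1)$, $a(0)\asymp1$, $a(+\infty)=1+o(1)$, and*
$$a'\asymp\beta a\ \ (z\le0),\qquad0<\frac{a'}{T^2}\le C\beta e^{-\beta|z|/C},\qquad|G'|\le Cs\le C(\beta^{-1}+|z|).\tag{9.1}$$

*Proof.* Integration gives $\int w\,dz=c$ and
$$s=\frac1c\int_{-\infty}^z(1-e^{-c(z-z')})w\,dz',\qquad Y=\frac1c\int_{-\infty}^z(1-e^{-\omega(z-z')})w\,dz'.$$
Hence $s$ increases from $0$ to $1$, and $s/d\le Y\le s$. Also $dY'=s'+c(s-Y)$, so $G'=c\beta(s-Y)\in[0,3cs]$.

Regard $Q=s'$ and $w$ as functions of $s$. Then
$$\tfrac12Q^2+c\int_0^sQ=\int_0^sw,\qquad Q=c(1-s)-\int_s^1\frac wQ.\tag{9.2}$$
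Moreover $w_0/d\le w\le w_0$, where $w_0=\frac12\beta^2se^{-\beta s/(1-s)}$. The first identity gives $Q\le\min(\beta s,1)$. At $s=1$, together with $Q\le c(1-s)$ and $\int_0^1w=\frac12+o(1)$, it gives $c^2\ge1-o(1)$.

For $s\ge\beta^{-1/2}$ we have $w\le(1-s)^2/\beta$. Since $T$ is decreasing and integrable at $+\infty$, it follows that $T^{-1}\int_z^\infty w\to0$ as $z\to\infty$. Thus $Q/(1-s)\to c$ as $s\to1$. As long as $Q\ge c(1-s)/2$ on $[s,1)$, the second identity improves this to $Q\ge(c-C/\beta)(1-s)$. The improved bound therefore holds on all of $[\beta^{-1/2},1)$. As $Q\le1$, we conclude that $c=1+o(1)$.

For $s\le\beta^{-1/2}$, we have $\int_0^sw\asymp\min(\beta s,1)^2$, and $\int_0^sQ$ is negligible in comparison. Altogether,
$$s'\asymp\min(\beta s,1)(1-s).\tag{9.3}$$

For $z\le0$ it follows that $Y'\asymp\beta s$ and $w\asymp\beta^2s$. Since $a'=e^{\omega z}w/d$, we get $a'\asymp\beta a$ and $a(0)\asymp1$. For $z\ge0$, (9.3) gives $s/(1-s)\ge z/C$, and so $w/T^2\le C\beta e^{-\beta z/C}$. These bounds and $s'\le1$ prove (9.1). Finally, $a(+\infty)=d^{-1}\int e^{\omega z}w=c/d+O(1/\beta)$. ∎

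We now use the weight $\gamma=e^{\omega z/2}$.

**Lemma 9.2.** *There is an absolute constant $R$ such that the following holds for every flame when $\beta$ is large.*

(a) *For real $k$, the spectrum of $\mathcal L_k$ in $\operatorname{Re}\lambda>-1/20$ consists of isolated eigenvalues. Those with $\operatorname{Re}\lambda\ge0$ satisfy $|\lambda|+k^2<R$.*

(b) *On the domain*
$$\Omega=\{(\lambda,k^2)\in\mathbb C^2:\ |\lambda|+|k^2|<2R,\ \operatorname{Re}\lambda>-\tfrac1{20},\ \operatorname{Re}k^2>-\tfrac1{20}\}$$
*there is an analytic function $\mathcal D$ whose zeros, for real $k$, are the eigenvalues. Simple zeros in $\lambda$ are algebraically simple eigenvalues. Uniformly on $\Omega$,*
$$\mathcal D=1-\frac1\Gamma+\frac{\ell}{2\Gamma^3}(2\lambda+1-\Gamma)+o(1),\qquad\Gamma=\sqrt{1+4\lambda+4k^2}.\tag{9.4}$$

The limit in (9.4) is Sivashinsky's dispersion relation.

*Proof.* The limiting operators at $\pm\infty$ are triangular, and their weighted spectra lie in $\operatorname{Re}\lambda\le-c^2/(4d)$. To the right of this line, the spectrum consists of isolated eigenvalues of finite multiplicity, and the weighted generalized eigenfunctions decay exponentially [He, Chapter 5]. We may therefore work in weighted $L^2$.

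*Reformulation.* In the variables $(Y,G)$, system (1.2) reads
$$Y_t=d\Delta Y-w,\qquad G_t=\Delta G+\ell Y_t,$$
and $\partial w/\partial G=w/T^2$. Write the perturbations of $Y$ and $G$ as $e^{-\omega z/2}ar$ and $e^{-\omega z/2}\zeta$. Taking the Fourier transform in $z$, the second equation becomes
$$\hat\zeta(p)=\ell\,\frac{\lambda+c\omega/2-icp}{\lambda+k^2+p^2+c\omega/2-\omega^2/4-i(c-\omega)p}\ \widehat{ar}(p).\tag{9.5}$$
In the first equation, we eliminate the large coefficient $w_Y$ by means of $dY'''+cY''=w_YY'+w_GG'$. The resulting weak form is
$$\int a^2\Big(d\,r'\bar\psi'+\big(\lambda+dk^2+\tfrac14d\omega^2\big)r\bar\psi\Big)=d\int aa'\Big[\Big(\omega+\frac{G'}{T^2}\Big)r-\frac{e^{-\omega z}}{T^2}\zeta\Big]\bar\psi .\tag{9.6}$$
Here $r$ and $\psi$ belong to the space $\mathcal V$ with norm $\|ar\|_2+\|ar'\|_2$. Since $a'/a$ is bounded, $\mathcal V=a^{-1}H^1$.

Put $\varrho=aa'/T^2$. We claim that
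$$\int\varrho|r|^2\le C\|ar\|_2\|ar'\|_2,\qquad\int\varrho|r-r(0)|^2\le C\beta^{-1}\|ar'\|_2^2.\tag{9.7}$$
On $z\ge0$ we have $a\asymp1$, so both bounds follow from (9.1) and the one-dimensional Sobolev inequalities. On $z\le0$ we have $\varrho\asymp(a^2)'$. The first bound there follows from $\int_{\mathbb R}(a^2)'|r|^2\le2\|ar\|_2\|ar'\|_2$. For the second, integrate $(a^2)'|r-r(0)|^2$ by parts over $(-\infty,0)$ and use $a^2\le C\beta^{-1}(a^2)'$.

*Large frequencies.* Let $\operatorname{Re}\lambda\ge0$, let $k$ be real, and set $E=1+|\lambda|+k^2$. The multiplier in (9.5) is at most $C(E+|p|)/(E+p^2)$. Hence $\|\zeta\|_\infty\le CE^{1/4}\|ar\|_2$. Take $\psi=r$ in (9.6), and consider real and imaginary parts. Since $\int\varrho e^{-2\omega z}\le C$, (9.7) gives
$$\|ar'\|_2^2+E\|ar\|_2^2\le C\|ar\|_2\|ar'\|_2+CE^{1/2}\|ar\|_2^2 .$$
Thus $E\le C$, which proves (a).

*Bounded frequencies.* On $\Omega$, the left side of (9.6) is uniformly coercive on $\mathcal V$, and $\|\zeta\|_{H^1}\le C\|ar\|_2$. By (9.1), (9.7) and $\int aa'=\frac12+o(1)$, the right side equals
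$$J(r)\,\overline{\psi(0)}+o(1)\|r\|_{\mathcal V}\|\psi\|_{\mathcal V},\qquad J(r)=\tfrac12\big(r(0)-\zeta(0)\big).$$
Moving the error to the left, we write (9.6) as $\mathfrak b(r,\psi)=J(r)\overline{\psi(0)}$. The form $\mathfrak b$ is coercive and analytic on $\Omega$. Let $r_*$ solve $\mathfrak b(r_*,\psi)=\overline{\psi(0)}$ for all $\psi$, and put $\mathcal D=1-J(r_*)$.

The eigenvalue problem is now $r=J(r)r_*$. It has a nonzero solution exactly when $\mathcal D=0$, and that solution is unique up to a factor. A Jordan chain at $\lambda_0$ would give a family $r(\lambda)$ with $J(r)=1$ at $\lambda_0$ and $r=J(r)r_*+O((\lambda-\lambda_0)^2)$. Applying $J$ shows that $\mathcal D$ would then have a multiple zero.

To compute the limit, let $r_0=(2/\Gamma)e^{-\Gamma\max(z,0)/2}$. By Lemma 9.1,
$$\mathfrak b(r_0,\psi)=\int_0^\infty\big(r_0'\bar\psi'+\tfrac14\Gamma^2r_0\bar\psi\big)+o(1)\|\psi\|_{\mathcal V}=\overline{\psi(0)}+o(1)\|\psi\|_{\mathcal V}.$$
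Coercivity gives $\|r_*-r_0\|_{\mathcal V}=o(1)$. Hence $r_*(0)=2/\Gamma+o(1)$, and $ar_*-r_0\mathbf 1_{z>0}\to0$ in $L^2$. Up to an error $o(1)$ in $L^2$, the kernel of the multiplier (9.5) is
$$\ell\,\Gamma^{-1}(\lambda+\tfrac12-\partial_z)e^{-\Gamma|z|/2}.$$
Therefore $\zeta_*(0)=\ell\,\Gamma^{-3}(2\lambda+1-\Gamma)+o(1)$, and (9.4) follows. ∎

**Theorem 9.3.** *For every sufficiently large $\beta$ there is $\ell_*=2+o(1)$ such that (1.2), with $d=1+\ell/\beta$, has a family of fronts satisfying Hypotheses 3.1–3.3 on an interval $[\ell_*,\ell^*]$. At $\ell_*$ one has $c=1+o(1)$ and $\kappa=4+o(1)$. Consequently Theorem 8.2 and Corollary 8.3 hold for (1.2), with constants depending on $\beta$.*

*Proof.* Near the origin, the limit in (9.4) is $2\lambda+(2-\ell)k^2$ plus terms of higher order. Thus, for every flame, the translational eigenvalue is algebraically simple. By analyticity, the Taylor coefficients of $\lambda(k)$ converge to those of the limiting relation. In particular, $\mu=\ell/2-1+o(1)$.

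*Existence.* For $\ell=0$ we have $Y=1-T$, and the equation is scalar. Its nonlinearity is positive on $(0,1)$ and has derivative zero at $T=0$. Its front of minimal speed decays exponentially [AW], so it is a flame.

For general $\ell$, flames are the orbits of
$$s'=\Sigma-cs,\qquad dY'=\Sigma-cY,\qquad\Sigma'=w$$
that join the one-dimensional unstable manifold of the origin to the two-dimensional strong stable manifold of $(1,1,c)$. This is one smooth condition on $(c,\ell)$. If its $c$-derivative vanished, differentiating the orbits in $c$ would produce a solution of $\mathcal L_0\psi=-\phi'$ in the weighted space. That contradicts simplicity, so flames continue locally in $\ell$. By Lemma 9.1 and (9.3), the normalized flames form a compact set for fixed $\beta$. The branch therefore extends over $[0,3]$.

*The threshold.* Let $\ell_*$ be the largest zero of the continuous function $\mu$ on this branch. Then $\ell_*=2+o(1)$, and $\mu>0$ for $\ell>\ell_*$. At $\ell=2$, the limiting relation is equivalent to
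$$2\lambda=-(\Gamma-1)^2(\Gamma+1),\qquad4k^2=(\Gamma^2-1)(2\Gamma-1).$$
If $\operatorname{Re}\lambda\ge0$ and $k$ is real, then $\operatorname{Re}\Gamma\ge1$. The cubic for $\Gamma$ has exactly one root in $[1,\infty)$. Its roots sum to $1/2$, so nonreal roots have negative real part. The only zero with $\operatorname{Re}\lambda\ge0$ is therefore $(\lambda,k)=(0,0)$, and near it $\lambda=-4k^4+O(k^6)$.

Hence $\kappa=4+o(1)$ at $\ell_*$. In a fixed neighborhood of the origin, the only zeros of $\mathcal D$ are $\lambda(k)=-\kappa k^4+O(k^6)$, with a uniform remainder. These are negative for real $k\ne0$. Outside that neighborhood, Lemma 9.2 excludes spectrum in $\operatorname{Re}\lambda\ge0$. This proves Hypothesis 3.3, with $\alpha_\pm$ equal to the value of $\omega/2$ at $\ell_*$.

Hypothesis 3.1 follows from Lemma 9.1 with $\omega_-=\beta/C$ and $\omega_+=3/4$. Hypothesis 3.2 holds with $u=(T-1,Y)$, since $\partial_{u_2}f_2(0)=-\beta^2/2$. ∎

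## Appendix A. The equation with a bounded force

We prove Proposition 8.1, writing $(t,x)$ for $(\tau,\xi)$. We treat the family
$$h_t+\tfrac12h_x^2+\nu h_{xx}+h_{xxxx}=F,\qquad0\le\nu\le1,\quad|F|\le1,$$
which is invariant under $h\mapsto r^2h(r^4t,rx)$ for $0<r\le1$.

### A.1. A weighted energy inequality

Let $\varphi$ be a comparison function with $|\varphi_{xx}|\le2$ and $\sigma:=h-\varphi\ge1$. Suppose that
$$\varphi_t+\tfrac12\varphi_x^2+\nu\varphi_{xx}+\varphi_{xxxx}=-\beta(t)-g,\qquad\beta\ge0,\quad|g|\le C\sigma .$$
In both applications $\sigma$ grows linearly or quadratically in $x$, which justifies the integrations by parts. With $v=\sigma_x$, put
$$I=\int\frac{v^2}{\sigma^{5/2}},\qquad J=\int\frac{v^2}{\sigma^{7/2}},\qquad P=\int\frac{v_{xx}^2}{\sigma^{5/2}},$$
$$Q=\int\frac{v^4}{\sigma^{7/2}},\qquad X=\int\frac{v^6}{\sigma^{13/2}},\qquad Y=\int\frac{v^2v_x^2}{\sigma^{9/2}}.$$

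**Lemma A.1.** *There is an absolute $\eta>0$ such that, whenever $X\le\eta(X+Y+Q)$,*
$$\dot I\le-\tfrac14Q-\tfrac52\beta J+CI+C\int\sigma^{-5/2}(1+g_x^2).\tag{A.1}$$
*The condition holds, in particular, if $4I\le\eta$.*

*Proof.* Let $W=2\sigma^{-5/2}v_x-\frac52\sigma^{-7/2}v^2$, so that $Wv=(\sigma^{-5/2}v^2)_x$. Then
$$\dot I=-\int W\sigma_t=\int W\big(\varphi_xv+\tfrac12v^2+\nu v_x+v_{xxx}-\beta-g-F\big).$$
Integration by parts and the Cauchy–Schwarz inequality give
$$\int W\varphi_xv\le2I,\qquad\tfrac12\int Wv^2=-\tfrac5{12}Q,\qquad\int W=\tfrac52J,$$
$$-\int Wg\le CI+\int\sigma^{-5/2}g_x^2,\qquad\int Wv_{xxx}\le-2P+C\sqrt{(X+Y)P}.$$
Similarly, $\int\sigma^{-5/2}v_x^2\le\sqrt{IP}+\frac52\sqrt{IY}$. Hence the terms containing $\nu$ and $F$ are at most
$$C\Big(\sqrt{IP}+\sqrt{IY}+I+\int\sigma^{-5/2}\Big).$$

Writing $v^2v_x=(v^3)_x/3$ and integrating by parts gives $Y\le\frac13\sqrt{XP}+\frac32\sqrt{XY}$. Thus $Y\le\sqrt{XP}+3X$. The assumed condition now implies $X+Y\le C\sqrt\eta\,(P+Q)$, and (A.1) follows by absorption.

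For the last assertion, note that $X\le\|v/\sigma\|^4I$ and
$$\|v/\sigma\|^4\le\int\big|\big((v/\sigma)^4\big)_x\big|\le4\sqrt{QY}+4\sqrt{QX}\le4(X+Y+Q).\qquad∎$$

### A.2. Comparison with the inviscid equation

Let $S_tg(x)=\inf_{x'}\{g(x')+|x-x'|^2/(2t)\}$ be the Hopf–Lax semigroup. It is a contraction in the supremum norm and does not increase Lipschitz constants. Moreover, $S_tg-x^2/(2t)$ is concave, and $0\le g-S_tg\le\frac t2\operatorname{Lip}(g)^2$. For $s>0$, define
$$h^s(t)=S_{\min(s,t)}h\big((t-s)_+\big),\qquad\delta(s)=\sup_t\|h-h^s\|,\qquad\Lambda(s)=\sup_t\operatorname{Lip}h^s .$$
Both suprema are over $[0,\Theta]$. They are finite, and $\Lambda(s)\ge M_0$.

**Lemma A.2.** $\delta(s)\le C(1+s+\Lambda(s)^2)$.

*Proof.* Let $N=1+\Lambda(s)+\delta(s)^{1/2}$. Each $h(t)$ is within $N^2$ of an $N$-Lipschitz function, and $h(0)$ is $N$-Lipschitz. Let $\varrho_\rho$ be a standard mollifier supported in $[-\rho,\rho]$, and let $\langle x\rangle=\sqrt{1+x^2}$.

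*Step 1: local energy.* We show that, for all $t$ and $x_0$,
$$\int_{x_0}^{x_0+N}h_x^2\le CN^3.\tag{A.2}$$
Take $x_0=0$ and $\bar h=\int\varrho_Nh$, so that $|h-\bar h|\le3N^2+N|x|$. For a large absolute constant $B$, let
$$\varphi=\bar h-2N^2\langle x/N\rangle-(B+3)N^2.$$
Then $\sigma\ge BN^2$ and $\sigma\asymp N(N+|x|)$. Since $-\bar h_t=\frac12\int\varrho_Nh_x^2+O(1)$, we may take $\beta=\frac12\int\varrho_Nh_x^2$, with $|g|\le CN^2$ and $|g_x|\le CN$.

Write $\sigma=\sigma_0+e$ with $|\partial_x\sigma_0|\le3N$ and $|e|\le N^2$. Replace one factor $v$ in $X$ by $\partial_x\sigma_0+e_x$, and integrate the second term by parts. This gives
$$X\le3B^{-3/2}\sqrt{QX}+CB^{-1}\big(X+\sqrt{XY}\big).$$
For large $B$, Lemma A.1 therefore applies at all times. Since $I^2\le Q\int\sigma^{-3/2}\le CN^{-2}Q$, it gives $\dot I\le-I+CN^{-2}$. Also $I(0)\le CN^{-2}$. Hence $I\le CN^{-2}$, which implies (A.2).

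*Step 2: upper bound.* Let $h_\rho=\varrho_\rho*h$ with $1\le\rho\le N$. By (A.2) and Jensen's inequality,
$$|h-h_\rho|\le C(N^3\rho)^{1/2},\qquad\partial_th_\rho+\tfrac12(\partial_xh_\rho)^2\le C(N/\rho)^{3/2}.$$
Integrate the second inequality along straight lines, and take $\rho=\max(1,\theta N)$ with $0<\theta\le1$. We obtain
$$h\le h^s+C\big(\theta^{1/2}N^2+N^{3/2}+\theta^{-3/2}s\big).\tag{A.3}$$

*Step 3: lower bound.* Fix a time interval of length $s'\le s$ and a point in space. Translate them to $[0,s']$ and $x=0$. Add a constant to $h$ so that $(S_{s'+1}h(0))(0)=0$. Set
$$\varphi_0=-\frac{x^2}{2(s'+1-t)},\qquad H=h-\varphi_0+b+\beta t,$$
with positive constants $b,\beta$ to be chosen. Then $H_0:=h(0)-\varphi_0(0)\ge0$.

For $p\in\mathbb R$, let $x_p=p(s'+1-t)$ and $\psi=\langle x-x_p\rangle$. Take $\varphi=\varphi_0-\psi-b-\beta t$, so that $\sigma=H+\psi$. We have
$$\partial_t\varphi_0+\tfrac12(\partial_x\varphi_0)^2=0,\qquad\psi_t+\psi_x\,\partial_x\varphi_0=-\frac{(x-x_p)\psi_x}{s'+1-t}.$$
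Consequently $|g|\le C\psi$ and $|g_x|\le C$.

Work on a time interval on which $H\ge0$, so that $\sigma\ge\psi$. Within distance $R$ of any point there is a point where $\sigma\ge R$. Hence $\sigma^{-1/4}\le R^{-1/4}+\frac14\sqrt{IR}$. Choosing $R=I^{-2/3}$ gives
$$\sigma\ge\max\big(\tfrac13I^{-2/3},\psi\big),\qquad\int\sigma^{-5/2}\le CI.\tag{A.4}$$
For any $R\ge1$, splitting $I$ at $\sigma=R$ gives $I\le RJ+CR^{-1/4}Q^{1/2}$. Take $\beta=C'R$ with $C'$ large. Then (A.1) implies
$$\dot I\le-I+CR^{-1/2}\qquad\text{while }I\le I_*:=\min(\eta/4,1/30).$$
Fix $R$ so that $CR^{-1/2}<I_*$. The inequality $I<I_*$ is then preserved in time.

To check it initially, put $j=\partial_x\varphi_0(0,x)$. Then
$$0\le H_0(x+j)\le H_0(x)+2N^2+N|j|-j^2/2,$$
so $j^2\le4H_0+CN^2$. Together with (A.2), this gives
$$I(0)\le C\int\frac{h_x^2+H_0+N^2}{(H_0+b+\psi)^{5/2}}\le C\big(N^3b^{-5/2}+N^2b^{-3/2}+b^{-1/2}\big).$$
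The right side is less than $I_*$, uniformly in $p$, for $b=C''N^{4/3}$.

Now (A.4) gives $\sigma\ge2$, and hence $H(t,x_p)\ge1$. Since $p$ is arbitrary, $H\ge1$ everywhere. As $H\to\infty$ when $|x|\to\infty$, continuity shows that $H\ge0$ throughout $[0,s']$. Evaluating at $(s',0)$ and undoing the translations, we obtain
$$h\ge S_1h^s-C(N^{4/3}+s)\ge h^s-\tfrac12\Lambda(s)^2-C(N^{4/3}+s).\tag{A.5}$$

Finally, combine (A.3) and (A.5) with $N^2\le3(1+\Lambda(s)^2+\delta(s))$. For small $\theta$, Young's inequality lets us absorb $\delta(s)$ into the left side. ∎

### A.3. Proof of Proposition 8.1

For $s\ge\Theta$ we have $h^s(t)=S_th(0)$ and $\Lambda(s)=M_0$. Lemma A.2 with $s=\Theta$ gives the asserted bound on $\|h(\Theta)\|$. In the periodic case, the infimum defining $S_s$ is attained within distance $L/2$, so $\Lambda(s)\le M_0+1$ for $s\ge L$.

If $g_1-x^2/(2s)$ is concave and $\|g_1-g_2\|\le\delta$, then for every $\rho>0$,
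$$\operatorname{Lip}g_1\le\operatorname{Lip}g_2+2\delta/\rho+\rho/(2s).$$
For $t\ge s$, apply this to $h^s(t)=S_sh(t-s)$ and $h^{2s}(t)=S_sh^s(t-s)$. For $t\le s$, use $\operatorname{Lip}h^s(t)\le M_0$. Optimizing in $\rho$ gives
$$\Lambda(s)\le\Lambda(2s)+2\sqrt{\delta(s)/s}.\tag{A.6}$$
By scaling, Lemma A.2 also gives
$$\delta(s)\le C\big(r^{-2}+r^{-6}s+r^4\Lambda(s)^2\big),\qquad0<r\le1.\tag{A.7}$$

Let $s_*=\Theta$, or $s_*=L$ in the periodic case, and let $E=M_0+\log(3+s_*)$. For a large constant $B$, put
$$s_j=2^jBE^{-4/3},\qquad r_j=\min(1,2^{j/8}E^{-1/3}).$$
Then (A.6) and (A.7) imply
$$\Lambda(s_j)\le\Lambda(s_{j+1})+C\big(1+2^{-3j/8}E+B^{-1/2}2^{-j/4}\Lambda(s_j)\big).$$
The first index with $s_j\ge s_*$ is at most $CE$. Summing up to this index, and absorbing the last term for large $B$, gives $\max_j\Lambda(s_j)\le CE$. Then (A.7) gives $\delta(s_0)\le CE^{2/3}$.

Rescale with $r=E^{-1/3}$. The rescaled solution has initial slope at most one, and $N\le C$ at $s=B$. By (A.2), the integrals of $h_x^2$ over unit intervals are uniformly bounded. For $t\le1$, the kernel $\mathcal G_t$ of $e^{-t(\nu\partial_x^2+\partial_x^4)}$ satisfies
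$$|\partial_x^j\mathcal G_t(x)|\le Ct^{-(1+j)/4}(1+|x|t^{-1/4})^{-2},\qquad j=0,1.$$
Hence $\|\partial_x\mathcal G_t*(F-\frac12h_x^2)\|\le Ct^{-1/2}$. Duhamel's formula from time $(t-1)_+$ gives $\|h_x\|\le C$. In the original scale this is $\|h_x\|\le CE$. ∎

## References

[AHW] D. Ambrose, F. Hadadifard, J. D. Wright, *Well-posedness and asymptotics of a coordinate-free model of flame fronts*, SIAM J. Appl. Dyn. Syst. 20 (2021).

[AW] D. Aronson, H. Weinberger, *Multidimensional nonlinear diffusion arising in population genetics*, Adv. Math. 30 (1978).

[AL] M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).

[vB] G. van Baalen, *Phase turbulence in the complex Ginzburg–Landau equation via Kuramoto–Sivashinsky phase dynamics*, Comm. Math. Phys. 247 (2004).

[BHL] C.-M. Brauner, J. Hulshof, L. Lorenzi, *Rigorous derivation of the Kuramoto–Sivashinsky equation in a 2D weakly nonlinear Stefan problem*, arXiv:0907.2758.

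[CEES] P. Collet, J.-P. Eckmann, H. Epstein, J. Stubbe, *A global attracting set for the Kuramoto–Sivashinsky equation*, Comm. Math. Phys. 152 (1993).

[GLY] A. Ghazaryan, Y. Latushkin, X. Yang, *Stability of a planar front in a multidimensional reaction-diffusion system*, arXiv:1707.00193.

[GO] L. Giacomelli, F. Otto, *New bounds for the Kuramoto–Sivashinsky equation*, Comm. Pure Appl. Math. 58 (2005).

[GR] L. Glangetas, J.-M. Roquejoffre, *Bifurcations of travelling waves in the thermo-diffusive model for flame propagation*, Arch. Rational Mech. Anal. 134 (1996).

[GJO] M. Goldman, M. Josien, F. Otto, *New bounds for the inhomogenous Burgers and the Kuramoto–Sivashinsky equations*, arXiv:1503.06059.

[HS] M. Haragus, A. Scheel, *Corner defects in almost planar interface propagation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006).

[He] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Springer, 1981.

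[IKX] B. Ingimarson, I. Kukavica, Q. Xu, *An $L^{5/6}$ bound for the periodic Kuramoto–Sivashinsky equation*, arXiv:2611.04134.

[K] T. Kapitula, *Multidimensional stability of planar travelling waves*, Trans. Amer. Math. Soc. 349 (1997).

[KKS] K. Khanin, D. Khmelev, A. Sobolevskii, *On the velocities of Lagrangian minimizers*, Mosc. Math. J. 5 (2005).

[Ku] Y. Kuramoto, *Instability and turbulence of wavefronts in reaction-diffusion systems*, Progr. Theoret. Phys. 63 (1980).

[MS] A. Mielke, G. Schneider, *Attractors for modulation equations on unbounded domains: existence and comparison*, Nonlinearity 8 (1995).

[O] F. Otto, *Optimal bounds on the Kuramoto–Sivashinsky equation*, J. Funct. Anal. 257 (2009).

[RW] B. de Rijk, J. van Winden, *Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations*, arXiv:2601.05832.

[Sc] G. Schneider, *Error estimates for the Ginzburg–Landau approximation*, Z. Angew. Math. Phys. 45 (1994).

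[Si] G. Sivashinsky, *Nonlinear analysis of hydrodynamic instability in laminar flames I*, Acta Astronaut. 4 (1977).

[Tm] R. Temam, *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, 2nd ed., Springer, 1997.

[Te] D. Terman, *Stability of planar wave solutions to a combustion model*, SIAM J. Math. Anal. 21 (1990).

[WZ] D. Wilczak, P. Zgliczyński, *A geometric method for infinite-dimensional chaos: symbolic dynamics for the Kuramoto–Sivashinsky PDE on the line*, J. Differential Equations 269 (2020).
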